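\documentclass{amsart}
\title{On the flatness of deformed double current algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\usepackage{enumitem}

\newtheorem*{thm}{Theorem}
\newtheorem*{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\newtheorem*{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Lsl}{\mathfrak{sl}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Lz}{(\!(z^{-1})\!)}

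\begin{document}

\begin{abstract}
Let $\g$ be a complex simple Lie algebra of rank at least two, and let $\ft$ be the universal central extension of $\g[u,v]$. The deformed double current algebra of Guay and Yang is obtained by deforming a set of defining relations of $U(\ft)$. It is known to be a flat deformation in type $A$, where one can use Cherednik algebras, but its flatness in the other types has remained open. We prove that it is flat in every type. We also equip it with a meromorphic coproduct, which answers a question of Guay, Nakajima and Wendlandt, and we show that there are no other homogeneous quantizations of $\ft$. The proofs adapt the method of primitive elements used by Gautam, Wendlandt and Xu for the uniqueness of Yangians, and combine it with the Joseph ideal.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\setlength{\parskip}{5pt}

\section{Introduction}\label{sec:intro}

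\subsection{}\label{ssec:summary}
Throughout this article, $\g$ is a complex simple Lie algebra of rank at least two. Its invariant form $(\cdot,\cdot)$ is normalized so that long roots have square length $2$. Set $A=\C[u,v]$. By a theorem of Kassel \cite{Kas}, the universal central extension of the double current algebra $\g\otimes A$ is
\[
\ft=(\g\otimes A)\oplus A\,du\wedge dv,\qquad [xf,yg]=[x,y]fg+(x,y)\,df\wedge dg .
\]
It is bigraded by $\deg u=\deg du=(1,0)$ and $\deg v=\deg dv=(0,1)$.

Deformed double current algebras are meant to play for $\ft$ the role that Yangians play for $\g[u]$. They were introduced by Guay in type $A$, where he proved that they are flat deformations of $U(\ft)$ \cite{Gu}. For general $\g$ they were studied by Guay and Yang \cite{GY}, and they provide the coefficients of the elliptic Casimir connection \cite{TLY}. Outside of type $A$, two basic questions have, as far as we know, remained open. The first is whether the deformation is flat, that is, whether a Poincar\'e--Birkhoff--Witt theorem holds. The second, raised in the introduction of \cite{GNW}, is whether it has a coproduct. Our purpose is to answer both.

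\subsection{The deformed double current algebra}\label{ssec:defn}
Let $\h\subset\g$ be a Cartan subalgebra and $\{e_k\}$ an orthonormal basis of $\g$. Write $a\circ b=\frac12(ab+ba)$, and define
\[
S(x,y)=\frac12\sum_k\,[x,e_k]\circ[e_k,y]\in U(\g)\qquad\forall\;x,y\in\g .
\]
If $\g=\Lsl_r$, let $x\diamond y\in\g$ be the traceless part of the matrix $\frac12(xy+yx)$, and let $c\in\C$ be arbitrary. In all other types, set $x\diamond y=0$ and $c=0$.

Given a $\g$-module homomorphism $\sigma:\g\otimes\g\to U(\g)$, let $D(\sigma)$ be the unital associative $\C[\hbar]$-algebra with generators $Z$ and $x,K(x),Q(x)$, for $x\in\g$, and the following relations, in which $h,h'$ range over $\h$:
\begin{enumerate}[label=(D\arabic*), ref=D\arabic*]\setlength{\itemsep}{3pt}
\item\label{D1} $x\mapsto x$ is a Lie algebra homomorphism, $K$ and $Q$ are $\g$-module homomorphisms, and $Z$ commutes with $\g$.
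\item\label{D2} $[K(h),K(h')]=0=[Q(h),Q(h')]$.
\item\label{D3} $[K(h),Q(h')]=(h,h')Z+\hbar\,\sigma(h,h')$.
\end{enumerate}
This algebra is bigraded, with $x$, $K(x)$, $Q(x)$ in degrees $(0,0)$, $(1,0)$, $(0,1)$, and with $Z$ and $\hbar$ in degree $(1,1)$. The \emph{deformed double current algebra} is
\[
D_c=D(\sigma_c),\qquad\text{where}\qquad \sigma_c(x,y)=S(x,y)+c\,x\diamond y .
\]
We compare this with the presentation of \cite{GY} in Remark \ref{rem:GY}. The parameter $c$ accounts for the second parameter of \cite{Gu}.

\subsection{Main results}\label{ssec:main}
The elements $x$ and $K(x)$ define a Lie algebra homomorphism $\g[u]\to D_c$; see Section \ref{ssec:Lie}. Let $\Omega=\sum_ke_k\otimes e_k$, and identify $\g[u]\otimes\g[u]$ with $(\g\otimes\g)[u_1,u_2]$. Expanding in powers of $z^{-1}$, we may then regard
\[
\rho_z(x)=\frac{[x\otimes1,\Omega]}{z+u_1-u_2}
\]
as a series with coefficients in $D_c\otimes D_c$. Tensor products of $\C[\hbar]$-modules are taken over $\C[\hbar]$, and we write $\square(a)=a\otimes1+1\otimes a$.

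\begin{thm}\label{thm:main}
The algebra $D_c$ has the following properties.
\begin{enumerate}\setlength{\itemsep}{3pt}
\item\label{main-1} It is a free $\C[\hbar]$-module, and $D_c/\hbar D_c\cong U(\ft)$.
\item\label{main-2} There is an algebra homomorphism $\Delta_z:D_c\to(D_c\otimes D_c)\Lz$ with
\begin{equation}\label{eq:Delta}
\begin{aligned}
\Delta_z(x)&=\square(x), &\qquad \Delta_z(K(x))&=\square(K(x))+z\,x\otimes1,\\
\Delta_z(Z)&=\square(Z), & \Delta_z(Q(x))&=\square(Q(x))+\hbar\rho_z(x).
\end{aligned}
\end{equation}
\item\label{main-3} Every homogeneous quantization of $\ft$, in the sense of Section \ref{ssec:quant}, is isomorphic to $(D_c,\Delta_z)$ for exactly one $c$. In particular, there is only one outside of type $A$.
\item\label{main-4} The centre of $D_c$ is $\C[\hbar,Z]$, unless $\g=\Lsl_r$ and $c=\pm r/2$.
\end{enumerate}
\end{thm}

The proof of \eqref{main-1} gives a faithful family of representations by differential operators, for the same parameters as in \eqref{main-4}; see Theorem \ref{thm:faithful}. In rank at least three we also classify the homogeneous deformations of $U(\ft)$ without assuming any coproduct. They depend on only one further parameter, which comes from a Moyal-type twist; see Theorem \ref{thm:class}.

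\subsection{Outline of proof}\label{ssec:outline}
Our starting point is the proof of the uniqueness of Yangians by Gautam, Wendlandt and Xu \cite{GWX}. They use a presentation of $\g[u]$ whose essential relations involve only Cartan elements. They show that the error in each relation is a primitive element, and then that there is no room for such an element. We apply this idea both to the relations that we impose and to any unexpected relations that they might imply.

In Section \ref{sec:prelim} we show that \eqref{D1}--\eqref{D3} present $\ft$ when $\hbar=0$. In Section \ref{sec:coproduct} we construct $\Delta_z$. Only one relation is difficult to check, and a weight argument shows that its error vanishes. Flatness is proved in Section \ref{sec:flat}. The coproduct forces an unexpected relation of minimal order to be primitive. Translations in $u$ and $v$ then reduce it to the single relation $Z=0$, which fails in a representation built from the Joseph ideal. Uniqueness is treated in Section \ref{sec:unique}. There the error in \eqref{D3} is primitive, and is therefore a multiple of $\diamond$. The cohomological step of \cite{GWX} is not needed, because the bigrading singles out the generators.

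\subsection{Remarks}\label{ssec:remarks}
We do not treat $\g=\Lsl_2$, for which relations of higher degree are required. The negative powers of $z$ in \eqref{eq:Delta} cannot be avoided: no homomorphism $D_c\to D_c\otimes D_c$ deforms the coproduct of $U(\ft)$, by Remark \ref{rem:pole}. Apart from standard Lie theory, we rely on two published results. They are the minimal presentation of $\g[u]$ and the description of the Joseph ideal, stated in Sections \ref{ssec:Lie} and \ref{ssec:Joseph}. Earlier work is discussed further in Section \ref{ssec:concluding}.

\section{Simple Lie algebras and double current algebras}\label{sec:prelim}

This section concerns the classical objects. Its main result is the presentation of $\ft$ given in Theorem \ref{thm:pres}.

\subsection{Simple Lie algebras}\label{ssec:Lie}
Let $R\supset R_+$ be the sets of roots and of positive roots, and let $\theta$ be the highest root. We identify $\h$ with $\h^*$, and fix root vectors $x_\alpha$ with $(x_\alpha,x_{-\alpha})=1$. Let $C=\sum_ke_k^2\in U(\g)$. It acts on $\g$ by $2h^\vee$, where $h^\vee$ is the dual Coxeter number. Since $R$ is irreducible of rank at least two, the roots other than a given pair $\pm\alpha$ span $\h$. Moreover, an endomorphism of $\h$ having every root as an eigenvector is a scalar.

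We use the following form of \cite[Thm.~2.13]{GNW}, recorded in \cite[\S2.4]{GWX}: \emph{the Lie algebra $\g[u]$ is generated by $\g$ and a copy $\g u$ of the adjoint module, subject only to $[hu,h'u]=0$ for $h,h'\in\h$.}

Let $N\subset\g\otimes\g$ be the common kernel of the bracket and the invariant form, and set $N_0=N\cap(\h\otimes\h)$. The kernel of the bracket is $N\oplus\C\Omega$. The adjoint module occurs in $\g\otimes\g$ twice in type $A$ and once otherwise, so
\begin{equation}\label{eq:HomN}
\Hom_\g(N,\C)=0\quad\text{and}\quad\Hom_\g(N,\g)=\C\,\diamond .
\end{equation}

\begin{lem}\label{lem:gen}
As $\g$-modules, $N$ is generated by $N_0$, and $N\oplus\C\Omega$ by $\h\otimes\h$.
\end{lem}
\begin{proof}
In degree two, the above presentation of $\g[u]$ says that $\wedge^2\h$ generates the antisymmetric part of $N$. The symmetric part is spanned by the tensors $x\otimes x$ with $(x,x)=0$. This quadric is irreducible and contains regular semisimple elements, so the elements conjugate to elements of $\h$ are dense in it. This proves the first assertion. The second follows, since $\h\otimes\h\not\subset N$.
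\end{proof}

\begin{rem}\label{rem:GY}
By the lemma, \eqref{D3} is equivalent to the existence of a $\g$-module homomorphism $P$ such that
\[
[K(x),Q(y)]=P([x,y])+(x,y)Z+\hbar\,\sigma(x,y)\qquad\forall\;x,y\in\g .
\]
In \cite{GY} there is no generator $Z$, and this relation is imposed for $x\otimes y=x_\alpha\otimes x_\beta$ with $\alpha+\beta\neq0$. The two definitions agree, because these tensors generate the kernel of the invariant form. Indeed, let $W$ be a submodule of $\g\otimes\g$ orthogonal to all of them. A vector of non-zero weight in $W$ has the form $h\otimes x_\alpha+x_\alpha\otimes h'$. Applying $x_\beta$ for $\beta\neq\pm\alpha$ gives $\beta(h)=\beta(h')=0$, so the vector is zero. Hence $W\subset\C\Omega$.
\end{rem}

\subsection{The map $S$}\label{ssec:S}
We write $\Delta$ for the standard coproduct of any enveloping algebra. The map $S$ is symmetric and $\g$-equivariant. For $h,h'\in\h$ its definition gives
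\begin{align}
S(h,h')&=\sum_{\alpha\in R_+}\alpha(h)\alpha(h')\,x_\alpha\circ x_{-\alpha},\label{eq:Shh}\\
(\Delta-\square)S(h,h')&=\sum_{\alpha\in R}\alpha(h)\alpha(h')\,x_\alpha\otimes x_{-\alpha}=[h\otimes1,[h'\otimes1,\Omega]].\label{eq:DS}
\end{align}
The operator $\sum_k\ad e_k\otimes\ad e_k$ acts on $x_\theta\otimes x_\theta$ by $2$ and on $\Omega$ by $-2h^\vee$. Therefore
\begin{equation}\label{eq:Sval}
S(x_\theta,x_\theta)=-x_\theta^2\quad\text{and}\quad\sum_kS(e_k,e_k)=h^\vee C .
\end{equation}

\subsection{A lemma on bilinear forms}\label{ssec:forms}
The next lemma amounts to the description of the generalized derivations of $\g$ due to Leger and Luks \cite{LL}. We include a proof.

\begin{lem}\label{lem:forms}
Let $B_1,B_2,B_3$ be bilinear forms on $\g$ such that
\[
B_1([x,y],s)+B_2([y,s],x)+B_3([s,x],y)=0\qquad\forall\;x,y,s\in\g .
\]
Then there are $w\in\g$ and scalars $\kappa_1,\kappa_2,\kappa_3$ with sum zero such that
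\[
B_i(x,y)=([x,y],w)+\kappa_i\,(x,y).
\]
\end{lem}
\begin{proof}
Write $(B_2-B_3)(x,y)=(x,Fy)$. Adding the hypothesis to the same identity with $x$ and $y$ exchanged gives $[Fx,y]=[x,Fy]$. Thus $[Fx,x]=0$, and $F$ preserves every Cartan subalgebra. Taking $x\in\h$ and $y=x_\alpha$ shows that $\alpha\circ F$ is a multiple of $\alpha$ on $\h$. So $F$ is a scalar on every Cartan subalgebra, and hence on $\g$. By cyclic symmetry, each $B_i$ differs from $B=\frac13(B_1+B_2+B_3)$ by a multiple of the invariant form. Moreover,
\begin{equation}\label{eq:cyc}
B([x,y],s)+B([y,s],x)+B([s,x],y)=0 .
\end{equation}

The solutions of \eqref{eq:cyc} form a $\g$-module containing the forms $([x,y],w)$. Every irreducible constituent of $\g\otimes\g$ has zero as a weight. It therefore suffices to show that the solutions of weight zero form a space of dimension at most $\dim\h$.

Let $B$ be such a solution, and put $b_\alpha=B(x_\alpha,x_{-\alpha})$. Evaluating \eqref{eq:cyc} on $x_\alpha,x_{-\alpha},h$ gives $B(\alpha,h)=-(b_\alpha+b_{-\alpha})\alpha(h)$. Hence $b=b_\alpha+b_{-\alpha}$ is independent of $\alpha$, and $B=-b\,(\cdot,\cdot)$ on $\h$. If three roots satisfy $\alpha+\beta+\gamma=0$, then evaluating on $x_{-\alpha},x_{-\beta},x_{-\gamma}$ gives $b_\alpha+b_\beta+b_\gamma=0$. Such triples exist, and adding the equations for a triple and its negative gives $b=0$. Thus $\alpha\mapsto b_\alpha$ is odd and additive, and its values on the simple roots determine $B$.
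\end{proof}

\subsection{A minimal presentation of $\ft$}\label{ssec:pres}
Let $\fa$ be the Lie algebra defined by \eqref{D1}--\eqref{D3} with $\hbar=0$, so that $D(\sigma)/\hbar D(\sigma)=U(\fa)$ for every $\sigma$. Presentations of this kind appear in \cite{Gu,GY}. The proof below also covers rank two.

\begin{thm}\label{thm:pres}
The assignment $x\mapsto x$, $K(x)\mapsto xu$, $Q(x)\mapsto xv$, $Z\mapsto du\wedge dv$ extends to an isomorphism $\psi:\fa\to\ft$.
\end{thm}
\begin{proof}
The map $\psi$ is well defined and surjective. We use the grading by total degree. The positive part of $\fa$ is generated by $\fa_1=K(\g)+Q(\g)$, and Lemma \ref{lem:gen} gives $\dim\fa_2\leq3\dim\g+1$. Hence $\psi$ is bijective in degrees at most two. Let $n\geq3$, and assume that $\psi$ identifies $\fa_m$ with $\ft_m$ for $m<n$. The polynomials below are homogeneous of positive degree, and in each formula their degrees add up to $n$.

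Choose a root $\alpha$, and $h\in\Ker\alpha$ with $(h,h)=1$. Then $df_1\wedge df_2=[hf_1,hf_2]$. By the inductive hypothesis, both $hf_1$ and $hf_2$ commute with $x_\alpha f_3$. The Jacobi identity and $\g$-equivariance now give
\[
[df_1\wedge df_2,\,xf_3]=0\quad\text{in }\fa_n,\qquad\forall\;x\in\g .
\]
Consequently a linear form $\chi$ on $\fa_n$ is determined by the numbers $\phi(xf,yg)=\chi([xf,yg])$, and these satisfy
\[
\phi([x,y]f_1f_2,sf_3)+\phi([y,s]f_2f_3,xf_1)+\phi([s,x]f_3f_1,yf_2)=0 .
\]
As $n\geq3$, one of $f$ and $g$ has degree at least two. Lemma \ref{lem:forms} therefore shows that
\[
\phi(xf,yg)=([x,y],w(f,g))+(x,y)\,\kappa(f,g),
\]
where $w$ is symmetric, $\kappa$ is antisymmetric, and
\[
w(f_1f_2,f_3)=w(f_1,f_2f_3),\qquad \kappa(f_1f_2,f_3)+\kappa(f_2f_3,f_1)+\kappa(f_3f_1,f_2)=0 .
\]
Moving variables between the two arguments, we see that $w(f,g)$ depends only on $fg$. If we set $\kappa(1,\cdot)=0$, then $\kappa$ becomes a cyclic $1$-cocycle on $A$, that is, a linear function of $f\,dg\in\Omega^1_A/dA$. By the Poincar\'e lemma it is a linear function of $df\wedge dg$. Hence $\chi$ factors through $\psi$, and $\psi$ is injective on $\fa_n$.
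\end{proof}

\subsection{Homogeneous deformations}\label{ssec:deform}
A \emph{homogeneous deformation} of $U(\ft)$ is a torsion free $\N^2$-graded $\C[\hbar]$-algebra $\cH$, where $\deg\hbar=(1,1)$, together with an isomorphism of bigraded algebras $\cH/\hbar\cH\cong U(\ft)$. Such an algebra is free over $\C[\hbar]$. Isomorphisms of deformations are required to be bigraded and to induce the identity on $U(\ft)$.

The ideal $\hbar\cH$ is zero in degrees $(k,0)$ and $(0,k)$. Thus $\cH$ contains $U(\g[u])$ and $U(\g[v])$, and we may set $K(x)=xu$ and $Q(x)=xv$ in $\cH$. The formula
\begin{equation}\label{eq:sigmaH}
\sum_i\,[K(x_i),Q(y_i)]=\hbar\,\sigma_\cH(\xi)\qquad\forall\;\xi=\sum_ix_i\otimes y_i\in N
\end{equation}
defines a $\g$-module homomorphism $\sigma_\cH:N\to U(\g)$. It depends only on the isomorphism class of $\cH$.

\begin{prop}\label{pr:recognition}
If $\sigma_\cH$ is the restriction of a $\g$-module homomorphism $\sigma:\g\otimes\g\to U(\g)$, then $\cH\cong D(\sigma)$.
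\end{prop}
\begin{proof}
Define $Z\in\cH$ by $\sum_k[K(e_k),Q(e_k)]=(\dim\g)Z+\hbar\sigma(\Omega)$. Since $\h\otimes\h\subset N\oplus\C\Omega$, the relations \eqref{D1}--\eqref{D3} hold. The resulting map $D(\sigma)\to\cH$ is bijective modulo $\hbar$ by Theorem \ref{thm:pres}. It is bigraded and $\cH$ is torsion free, so it is bijective by induction on the degree.
\end{proof}

\section{The deformed algebra: coproduct}\label{sec:coproduct}

In this section we prove Part \eqref{main-2} of Theorem \ref{thm:main}, without assuming that $D_c$ is flat. We then explain in which sense $\Delta_z$ is coassociative and cocommutative.

\subsection{Translations and the central element}\label{ssec:central}
There are commuting locally nilpotent derivations $\partial_u$ and $\partial_v$ of $D_c$ given by $\partial_uK(x)=x=\partial_vQ(x)$, and by zero on the remaining generators. They respect the relations because $\h$ commutes with $K(\h)$ and $Q(\h)$. Modulo $\hbar$ they act on $\ft$ as the partial derivatives.

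The second part of the following lemma is due to Guay and Yang \cite{GY} in rank at least three.

\begin{lem}\label{lem:central}\leavevmode
\begin{enumerate}
\item\label{central-1} Let $\mathcal A$ be an algebra with a homomorphism $U(\g)\to\mathcal A$, and let $F:\g\to\mathcal A$ be a $\g$-module homomorphism. Then $[F(h),\sigma_c(h',h'')]$ is symmetric in $h,h',h''\in\h$.
\item\label{central-2} The element $Z$ is central in $D_c$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $[F(h),x_\alpha]=\alpha(h)F(x_\alpha)$ and $[F(h),\h]=0$. By \eqref{eq:Shh}, the bracket in \eqref{central-1} equals
\[
\sum_{\alpha\in R}\alpha(h)\alpha(h')\alpha(h'')\,F(x_\alpha)\circ x_{-\alpha},
\]
which is symmetric. By \eqref{D2}, the element $[K(h),[K(h'),Q(h'')]]$ is symmetric in $h$ and $h'$. Together with \eqref{D3} and Part \eqref{central-1}, this gives
\[
(h',h'')\,[K(h),Z]=(h,h'')\,[K(h'),Z].
\]
Choosing $h'$ and $h''$ with $(h,h'')=0\neq(h',h'')$, we obtain $[K(h),Z]=0$. By equivariance, $Z$ commutes with $K(\g)$. The same argument applies to $Q$.
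\end{proof}

\subsection{Construction of $\Delta_z$ I}\label{ssec:Delta-1}
Let $\mathsf K(x)$ and $\mathsf Q(x)$ be the proposed images of $K(x)$ and $Q(x)$ in \eqref{eq:Delta}. It is clear that \eqref{D1} holds for them, and that the elements $\mathsf K(h)$ commute with one another. For $\alpha\in R$, set
\[
\Omega_\alpha=\frac{x_\alpha\otimes x_{-\alpha}}{z+u_1-u_2},\qquad\text{so that}\qquad\rho_z(h)=\sum_{\alpha\in R}\alpha(h)\,\Omega_\alpha .
\]
Then
\[
[\mathsf K(h),\Omega_\alpha]=\alpha(h)(z+u_1-u_2)\,\Omega_\alpha=\alpha(h)\,x_\alpha\otimes x_{-\alpha}.
\]
Using \eqref{eq:DS} and the fact that $h\diamond h'$ is primitive, we find
\begin{equation}\label{eq:KQ}
\begin{aligned}
[\mathsf K(h),\mathsf Q(h')]&=\square\big([K(h),Q(h')]\big)+\hbar\,(\Delta-\square)S(h,h')\\
&=(h,h')\,\square(Z)+\hbar\,\Delta(\sigma_c(h,h')).
\end{aligned}
\end{equation}
Thus \eqref{D3} holds as well.

\subsection{Construction of $\Delta_z$ II}\label{ssec:Delta-2}
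It remains to show that the error $E=[\mathsf Q(h),\mathsf Q(h')]$ vanishes. Let $h''\in\h$. By \eqref{eq:KQ} and the centrality of $Z$,
\[
[\mathsf K(h''),E]=\hbar\,[\mathsf Q(h),\Delta(\sigma_c(h'',h'))]-\hbar\,[\mathsf Q(h'),\Delta(\sigma_c(h'',h))].
\]
This is zero by Lemma \ref{lem:central}\,\eqref{central-1}, applied to $F=\mathsf Q$.

Suppose that $E\neq0$, and let $E_mz^m$ be its term of highest degree in $z$. The coefficient of $z^{m+1}$ in $[\mathsf K(h''),E]$ is $[h''\otimes1,E_m]$. Hence $E_m$ has weight zero for the adjoint action of $\h\otimes1$. On the other hand,
\[
E=\hbar\,[\square(Q(h)),\rho_z(h')]+\hbar\,[\rho_z(h),\square(Q(h'))]+\hbar^2[\rho_z(h),\rho_z(h')].
\]
All weights of $\h\otimes1$ occurring in the first two terms are roots. The component of weight zero in the third term is
\[
-\hbar^2\sum_{\alpha\in R}\alpha(h)\alpha(h')\,[\Omega_\alpha,\Omega_{-\alpha}],
\]
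in which the summands for $\alpha$ and $-\alpha$ cancel. So $E$ has no component of weight zero, and $E_m=0$. This contradiction proves Part \eqref{main-2} of Theorem \ref{thm:main}.

Note that $\Delta_z$ is bigraded if $\deg z=(1,0)$, and that it reduces to $(e^{z\partial_u}\otimes\Id)\Delta$ modulo $\hbar$.

\subsection{Tensor products}\label{ssec:tensor}
Consider $D_c$-modules on which $\hbar$ acts by a fixed scalar. We say that such a module is \emph{supported on} a finite set $\Sigma\subset\C$ if each of its vectors is annihilated by $\g\otimes f\C[u]$, for some non-zero $f\in\C[u]$ whose roots lie in $\Sigma$.

\begin{cor}\label{cor:tensor}
If $M$ and $M'$ are supported on disjoint sets $\Sigma$ and $\Sigma'$, then \eqref{eq:Delta} with $z=0$ makes $M\otimes M'$ a module supported on $\Sigma\cup\Sigma'$. The usual associativity and commutativity isomorphisms of vector spaces are $D_c$-linear for this product.
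\end{cor}
\begin{proof}
On a given vector, $(\g\otimes\g)[u_1,u_2]$ acts through a finite-dimensional quotient on which $u_1-u_2$ is invertible. Let $\mathcal O\subset\C\Lz$ be the ring of rational functions regular at $z=0$. Then $M\otimes M'\otimes\mathcal O$ is a submodule of $(M\otimes M')\Lz$, and we reduce it modulo $z$. The action of $\g[u]$ on the result is the usual one. On an iterated product, $Q(x)$ therefore acts by
\[
\sum_iQ(x)^{(i)}+\hbar\sum_{i<j}\frac{[x^{(i)},\Omega^{(ij)}]}{u_i-u_j},
\]
where superscripts indicate tensor factors. This does not depend on the bracketing, and each summand of the second sum is symmetric in $i$ and $j$.
\end{proof}

\section{The deformed algebra: flatness}\label{sec:flat}

We now prove Parts \eqref{main-1} and \eqref{main-4} of Theorem \ref{thm:main}. Both follow from Theorem \ref{thm:faithful}. Except in Section \ref{ssec:all}, we assume that $c\neq\pm r/2$ when $\g=\Lsl_r$.

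\subsection{The Joseph ideal}\label{ssec:Joseph}
Let $V(k\theta)$ be the irreducible $\g$-module of highest weight $k\theta$. We use the following result of Joseph and Garfinkle \cite{Jo,Ga}; see also \cite{BJ}. \emph{If $\g$ is not of type $A$, then $U(\g)$ has a maximal ideal $J$, generated by elements of filtration degree at most two, such that $U(\g)/J\cong\bigoplus_{k\geq0}V(k\theta)$ under the adjoint action.}

\begin{prop}\label{pr:B}
There are a quotient algebra $\B$ of $U(\g)$ and a scalar $\zeta\neq0$ such that $\B\cong\bigoplus_{k\geq0}V(k\theta)$ under the adjoint action, and
\begin{equation}\label{eq:B}
\sigma_c(x,y)+x\circ y=-\zeta\,(x,y)\quad\text{in }\B,\qquad\forall\;x,y\in\g .
\end{equation}
\end{prop}
\begin{proof}
Outside of type $A$, take $\B=U(\g)/J$. For $\g=\Lsl_r$, put $m=-c-r/2$. Let $\B$ be the degree zero part of the Weyl algebra in variables $s_1,\dots,s_r$, modulo the relation $\sum_is_i\partial/\partial s_i=m$. It is a quotient of $U(\g)$, and its associated graded algebra is the ring $\bigoplus_kV(k\theta)$ of functions on traceless matrices of rank at most one.

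In both cases, \eqref{eq:Sval} shows that the map $\Sym^2(\g)\to\B$ given by $S(x,y)+x\circ y$ vanishes on $V(2\theta)$. Its image therefore lies in $\C\oplus\g$, so that
\[
S(x,y)+x\circ y+c'\,x\diamond y=-\zeta\,(x,y)
\]
for some scalars $c'$ and $\zeta$.

Outside of type $A$ this is \eqref{eq:B}. By \eqref{eq:Sval} we have $\zeta\dim\g=-(h^\vee+1)C_0$, where $C_0\in\C$ is the image of $C$. The ideal $J$ is generated by $C-C_0$ and by non-trivial irreducible $\g$-submodules. If $C_0$ were zero, then $J$ would be properly contained in the augmentation ideal, which contradicts its maximality. Thus $\zeta\neq0$.

In type $A$, take $x=y=h=\operatorname{diag}(h_1,\dots,h_r)$ and act on the highest weight vector $s_1^m$. By \eqref{eq:Shh}, this gives
\[
\frac m2\big(rh_1^2+(h,h)\big)+m^2h_1^2+c'm\Big(h_1^2-\frac{(h,h)}r\Big)=-\zeta\,(h,h).
\]
Since $m\neq0,-r$, it follows that $c'=c$ and $\zeta=-m(m+r)/r\neq0$.
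\end{proof}

\subsection{Representations by differential operators}\label{ssec:reps}
Let $X_n\subset\C^n$ be the set of points with distinct coordinates $t_1,\dots,t_n$, and let $\mathcal D(X_n)$ be its ring of algebraic differential operators. Set
\[
\B_n=\big(\B^{\otimes n}\otimes\mathcal D(X_n)\big)[\hbar],\qquad\partial_i=\partial/\partial t_i .
\]

\begin{thm}\label{thm:faithful}
For each $n\geq0$ there is a homomorphism $\pi_n:D_c\to\B_n$ given by
\begin{align*}
\pi_n(x)&=\sum_ix^{(i)}, & \pi_n(K(x))&=\sum_ix^{(i)}t_i,\\
\pi_n(Z)&=n\zeta\hbar, & \pi_n(Q(x))&=\hbar\sum_ix^{(i)}\partial_i+\hbar\sum_{i<j}\frac{[x^{(i)},\Omega^{(ij)}]}{t_i-t_j}.
\end{align*}
Moreover, the ideal $T=\bigcap_{n\geq0}\Ker\pi_n$ is zero.
\end{thm}

The proof takes up the next three subsections.

\subsection{Proof of Theorem \ref{thm:faithful} I}\label{ssec:faithful-1}
The existence of $\pi_0$ is clear. For $n=1$, the relations \eqref{D1} and \eqref{D2} are immediate. Relation \eqref{D3} follows from \eqref{eq:B}, because $[ht_1,\hbar h'\partial_1]=-\hbar hh'$.

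Let $\iota_z:\B_{m+n}\to(\B_m\otimes\B_n)\Lz$ be the injective homomorphism which replaces $t_i$ by $t_i+z$ for $i\leq m$ and expands in $z^{-1}$. If $\pi_m$ and $\pi_n$ exist, then they send $xu^k$ to $\sum_ix^{(i)}t_i^k$. Hence
\begin{equation}\label{eq:fusion}
(\pi_m\otimes\pi_n)\,\Delta_z=\iota_z\,\pi_{m+n}
\end{equation}
on generators. By induction, all the $\pi_n$ exist and \eqref{eq:fusion} holds on $D_c$.

We record three properties of $T$ and of $\overline D=D_c/T$.
\begin{enumerate}[label=(T\arabic*), ref=T\arabic*]\setlength{\itemsep}{3pt}
\item\label{T1} \emph{$\overline D$ is torsion free and $T$ is bigraded.} Indeed, $\B_n$ is torsion free, and $\pi_n$ is bigraded if $\deg t_i=(1,0)=-\deg\partial_i$.
\item\label{T2} \emph{$T$ is stable under $\partial_u$ and $\partial_v$.} Indeed, one checks on generators that
\[
\pi_n(\partial_ua)=\Big[\sum_i\partial_i,\,\pi_n(a)\Big]\quad\text{and}\quad\hbar\,\pi_n(\partial_va)=\Big[\pi_n(a),\,\sum_it_i\Big].
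\]
\item\label{T3} \emph{$\Delta_z$ descends to a homomorphism $\overline D\to(\overline D\otimes\overline D)\Lz$.} Indeed, the maps $\pi_m\otimes\pi_n$ are jointly injective on the torsion free module $\overline D\otimes\overline D$, as one sees by extending scalars to $\C(\hbar)$. Now apply \eqref{eq:fusion}.
\end{enumerate}

\subsection{Primitive elements}\label{ssec:prim}
We need the following standard fact.

\begin{lem}\label{lem:prim}
Let $U=U(\mathfrak l)$ for a complex Lie algebra $\mathfrak l$. Let $I$ be a non-zero subspace of its augmentation ideal such that $\Delta(I)\subset I\otimes U+U\otimes I$. Then $I\cap\mathfrak l\neq0$.
\end{lem}
\begin{proof}
Let $a\in I$ be a non-zero element of minimal filtration degree $k$. Then $(\Delta-\square)(a)$ lies both in $U_{\leq k-1}\otimes U_{\leq k-1}$ and in $I\otimes U+U\otimes I$. These subspaces intersect trivially, since $U_{\leq k-1}\cap I=0$. Hence $a$ is primitive, and so belongs to $\mathfrak l$.
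\end{proof}

\subsection{Proof of Theorem \ref{thm:faithful} II}\label{ssec:faithful-2}
Let $I$ be the image of $T$ in $D_c/\hbar D_c=U(\ft)$. It lies in the augmentation ideal, since $T\subset\Ker\pi_0$. By \eqref{T1} and \eqref{T2}, it is bigraded and stable under $\partial_u$ and $\partial_v$. Reducing \eqref{T3} modulo $\hbar$ and taking the coefficient of $z^0$ gives
\[
\Delta(I)\subset I\otimes U(\ft)+U(\ft)\otimes I .
\]

In degree $(0,0)$, the algebra $D_c$ equals $U(\g)$ and $I$ coincides with $T$. As $\pi_1$ is injective on $\g$, Lemma \ref{lem:prim} with $\mathfrak l=\g$ shows that $I$ is zero in this degree. In particular, $U(\g)$ embeds in $\overline D$.

Suppose that $I\neq0$. By Lemma \ref{lem:prim}, it contains a non-zero homogeneous element of $\ft$. After differentiating, we may assume that this element is annihilated by $\partial_u$ and $\partial_v$, so that it lies in $\g$ or in $\C\,du\wedge dv$. The first case has just been excluded. Therefore
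\[
Z-\hbar a\in T\quad\text{for some }a\in U(\g).
\]
Since $Z$ is primitive, \eqref{T3} gives $\hbar(\Delta-\square)(a)=0$ in $\overline D\otimes\overline D$. Hence $a$ is primitive in $U(\g)$, that is, $a\in\g$. Applying $\pi_1$, we find that the image of $a$ in $\B$ is the non-zero scalar $\zeta$. This is impossible, because the image of $\g$ is the summand $V(\theta)$.

Thus $I=0$, which means that $T\subset\hbar D_c$. As $\overline D$ is torsion free, this gives $T=\hbar T$. Since $T$ is bigraded, it is zero. \qed

\subsection{Flatness for all parameters}\label{ssec:all}
The following corollary contains Part \eqref{main-1} of Theorem \ref{thm:main}. For $\lambda,\mu\in\C$ and arbitrary $c$, set
\[
D_{\lambda,\mu,c}=D(\sigma),\qquad\text{where}\qquad\sigma(x,y)=\lambda S(x,y)+\mu\,x\circ y+c\,x\diamond y .
\]

\begin{cor}\label{cor:flat}
Every $D_{\lambda,\mu,c}$ is a homogeneous deformation of $U(\ft)$.
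\end{cor}
\begin{proof}
Suppose first that $\lambda\neq0$, and that $c/\lambda\neq\pm r/2$ if $\g=\Lsl_r$. After rescaling $\hbar$, we may take $\lambda=1$. Then $D_c$ is a homogeneous deformation by Theorems \ref{thm:pres} and \ref{thm:faithful}. The associative product
\[
a*b=\sum_{k\geq0}\frac{(\mu\hbar)^k}{k!}\,(\partial_u^ka)(\partial_v^kb)
\]
on $D_c$ defines another one. In it, the commutator of $K(x)$ and $Q(y)$ has the additional term $\mu\hbar\,xy$. The maps $xy$ and $x\circ y$ agree on $N$, so this deformation is $D_{1,\mu,c}$ by Proposition \ref{pr:recognition}.

Now regard the parameters as indeterminates. Choose words in the generators which represent a basis of $U(\ft)$. By Theorem \ref{thm:pres} and induction on the degree, they span the resulting algebra over the polynomial ring in $\hbar$ and the parameters. The coefficients of any linear relation among them vanish for a Zariski dense set of parameters, and so they are zero. These words therefore form a basis, and remain one under every specialization.
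\end{proof}

\begin{rem}\label{rem:pole}
No $\C[\hbar]$-algebra homomorphism $D_c\to D_c\otimes D_c$ reduces to $\Delta$ modulo $\hbar$. Indeed, choose orthogonal $h,h'\in\h$ with $S(h,h')\neq0$. Write the images of $K(h)$ and $Q(h')$ as $\square(K(h))+\hbar a$ and $\square(Q(h'))+\hbar b$. By flatness, \eqref{D3} gives
\[
(\Delta-\square)S(h,h')=[a,\square(h'v)]+[\square(hu),b]\quad\text{in }U(\ft)\otimes U(\ft).
\]
The left-hand side is non-zero of degree $(0,0)$, whereas the right-hand side has no component in that degree.
\end{rem}

\subsection{The centre}\label{ssec:centre}
We prove Part \eqref{main-4} of Theorem \ref{thm:main}. Let $a\in D_c$ be central and set $L=\pi_n(a)$. Then $L$ commutes with $\sum_ix^{(i)}f(t_i)$ for all $x\in\g$ and $f\in\C[u]$. Let $L_m+L_{m-1}+\cdots$ be the full symbol of $L$, with $L_j$ of degree $j$ in the cotangent variables $p_i$. At a point of $X_n$, the numbers $f(t_i)$ and $f'(t_i)$ can be chosen freely.

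The terms of order $m$ in the commutator show that $L_m$ commutes with every $x^{(i)}$. As $\B^\g=\C$, it is scalar valued. The terms of order $m-1$ then give $x^{(i)}\,\partial L_m/\partial p_i=0$. Thus $L$ is a scalar valued function. It commutes with $\pi_n(Q(x))$, so $L\in\C[\hbar]$.

Next, for any element $b\in D_c$ there are $b_k\in\B_k$, independent of $n$ and zero for large $k$, such that
\[
\pi_n(b)=\sum_{k\geq0}\;\sum_{i_1<\dots<i_k}b_k^{(i_1\dots i_k)}\qquad\forall\;n\geq0 .
\]
Indeed, this holds for the generators and is preserved by sums and products. For $b=a$, induction on $k$ shows that $a_k\in\C[\hbar]$. Hence $\pi_n(a)=\sum_k\binom nka_k$ is a polynomial in $n=\pi_n(Z)/\zeta\hbar$. By Theorem \ref{thm:faithful}, $\hbar^ja\in\C[\hbar,Z]$ for some $j$. The powers of $Z$ are part of a $\C[\hbar]$-basis of $D_c$, and therefore $a\in\C[\hbar,Z]$.

\section{Uniqueness}\label{sec:unique}

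In this section we prove Part \eqref{main-3} of Theorem \ref{thm:main}, and then determine what happens when the coproduct is dropped. We end by comparing our results with the literature.

\subsection{Homogeneous quantizations}\label{ssec:quant}
A \emph{homogeneous quantization} of $\ft$ is a homogeneous deformation $\cH$ of $U(\ft)$, together with a $\C[\hbar]$-algebra homomorphism $\Delta_z:\cH\to(\cH\otimes\cH)\Lz$, such that:
\begin{enumerate}[label=(Q\arabic*), ref=Q\arabic*]\setlength{\itemsep}{3pt}
\item\label{Q1} $\Delta_z$ is bigraded, where $\deg z=(1,0)$.
\item\label{Q2} $\Delta_z$ reduces to $(e^{z\partial_u}\otimes\Id)\Delta$ modulo $\hbar$.
\item\label{Q3} For $x\in\g$, the part of $\Delta_z(xv)$ involving negative powers of $z$ is congruent to $\hbar\rho_z(x)$ modulo $\hbar^2$.
\end{enumerate}
The last axiom prescribes the cobracket. By Parts \eqref{main-1} and \eqref{main-2} of Theorem \ref{thm:main}, each $D_c$ is a homogeneous quantization.

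\begin{thm}\label{thm:unique}
Let $\cH$ be a homogeneous quantization of $\ft$. Then there is a unique $c$ for which $\cH\cong D_c$, and the isomorphism respects $\Delta_z$.
\end{thm}
\begin{proof}
In the degrees concerned, the axioms determine $\Delta_z$ exactly on $x$, $K(x)$ and $Q(x)$, and give the formulas \eqref{eq:Delta}. Apply $\Delta_z$ to \eqref{eq:sigmaH} with $\xi=\sum_ih_i\otimes h_i'\in N_0$, and take the coefficient of $z^0$. By \eqref{eq:DS}, we obtain
\[
(\Delta-\square)\,\sigma_\cH(\xi)=\sum_i\,[h_i\otimes1,[h_i'\otimes1,\Omega]]=(\Delta-\square)\,S(\xi).
\]
Thus the error $\sigma_\cH(\xi)-S(\xi)$ is primitive. By Lemma \ref{lem:gen}, the map $\sigma_\cH-S$ sends all of $N$ into $\g$. By \eqref{eq:HomN}, it equals $c\,\diamond$ for a unique $c$. Proposition \ref{pr:recognition} now provides the isomorphism. It respects $\Delta_z$ on the elements $x$, $K(x)$ and $Q(x)$, which generate $D_c$.
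\end{proof}

\subsection{Deformations without a coproduct}\label{ssec:class}

\begin{thm}\label{thm:class}
Suppose that $\g$ has rank at least three. Then every homogeneous deformation $\cH$ of $U(\ft)$ is isomorphic to $D_{\lambda,\mu,c}$ for a unique triple $(\lambda,\mu,c)$.
\end{thm}

The restrictions to $N_0$ of $S$, of $\circ$ and (in type $A$) of $\diamond$ are linearly independent. By Proposition \ref{pr:recognition} and Lemma \ref{lem:gen}, it is therefore enough to show that $\sigma=\sigma_\cH$ agrees on $N_0$ with a linear combination of them. We do so in the next two subsections.

We identify $U(\g[u])$ with $\Sym(\g[u])$ by symmetrization, which respects the adjoint action. For $\alpha\in R$, let $\partial_\alpha=\partial/\partial x_\alpha$. Let $\nabla_\alpha$ be the derivation of $\Sym(\h)$ extending $\alpha$, and let $\alpha^2$ be the linear form $\alpha\otimes\alpha$ on $N_0$. As the rank is at least three, $\alpha^2$ and $\beta^2$ are linearly independent whenever $\beta\neq\pm\alpha$.

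\subsection{Proof of Theorem \ref{thm:class} I}\label{ssec:class-1}
We first find $\lambda\in\C$ such that $\sigma-\lambda S$ maps $N_0$ into $\Sym(\h)$.

Let $y\in\Ker\alpha$, and let $y'\in\h\setminus\C\alpha$ be orthogonal to $y$. Choose $h\in\h$ orthogonal to $y'$ with $\alpha(h)\neq0$. Since $K(h)$ and $K(y)$ commute, \eqref{eq:sigmaH} gives
\[
[hu,\sigma(y\otimes y')]=[yu,\sigma(h\otimes y')].
\]
Comparing coefficients of $x_\alpha u$, we get $\partial_\alpha\sigma(y\otimes y')=0$. Exchanging the roles of $K$ and $Q$ gives $\partial_\alpha\sigma(y'\otimes y)=0$. Using an orthonormal basis of $\h$ whose first vector is proportional to $\alpha$, one sees that these tensors span $\Ker(\alpha^2)\subset N_0$. Hence
\[
\partial_\alpha\sigma(\xi)=\alpha^2(\xi)f_\alpha\qquad\forall\;\xi\in N_0
\]
for some $f_\alpha\in\Sym(\g)$. If $\beta\neq\pm\alpha$, the symmetry of second derivatives and the independence of $\alpha^2$ and $\beta^2$ give $\partial_\beta f_\alpha=0$. As $\sigma(\xi)$ has weight zero, it follows that
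\[
\sigma(\xi)=F_0(\xi)+\sum_{\beta\in R_+}\beta^2(\xi)F_\beta .
\]
Here $F_0(\xi)\in\Sym(\h)$, and $F_\beta=F_{-\beta}$ is a polynomial in $x_\beta x_{-\beta}$ without constant term, whose coefficients lie in $\Sym(\h)$. Let $F_\beta'$ be its derivative with respect to $x_\beta x_{-\beta}$.

Fix $\alpha\in R$. Choose an isotropic $y\in\Ker\alpha$ with $\beta(y)\neq0$ for all roots $\beta\neq\pm\alpha$. For instance, take $y=y_1+\sqrt{-1}\,y_2$, where $y_1,y_2\in\Ker\alpha$ are real, orthogonal and of equal length, and $y_1$ is generic. Since $x_\alpha$ annihilates $y\otimes y$, we have $[x_\alpha,\sigma(y\otimes y)]=0$.

The terms of this equation divisible by $x_\alpha$ show that $\nabla_\alpha$ annihilates the coefficients of $F_\beta$ for $\beta\neq\pm\alpha$. Letting $\alpha$ vary, we see that these coefficients are constants. The remaining terms give
\[
\sum_{\beta\in R\setminus\{\pm\alpha\}}\beta(y)^2\,F_\beta'\,[x_\alpha,x_\beta]\,x_{-\beta}=0 .
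\]
Suppose that $\gamma=\alpha+\beta$ is a root. The summand indexed by $\beta$ can share monomials only with the one indexed by $-\gamma$. We have $\beta(y)=\gamma(y)$, and the two structure constants are opposite by the invariance of the form. Hence $F'_\beta=F'_\gamma$. These are polynomials in different variables, so both are constant.

This applies, up to signs, to any two roots which are neither proportional nor orthogonal. Since $R$ is irreducible, there is a single $\lambda\in\C$ with $F_\beta=\lambda x_\beta x_{-\beta}$ for all $\beta$. By \eqref{eq:Shh}, the $\g$-module homomorphism $\tau=\sigma-\lambda S$ maps $N_0$ into $\Sym(\h)$.

\subsection{Proof of Theorem \ref{thm:class} II}\label{ssec:class-2}
Number the simple roots so that $\alpha_1$ is long and lies at an end of the Dynkin diagram. Let $\beta_j$ be the sum of the simple roots along the path from $\alpha_1$ to $\alpha_j$. The $\beta_j$ are roots and form a basis of $\h$. Since $(\beta_i+\beta_j,\alpha_1)\geq2$ and $\beta_i+\beta_j\neq\alpha_1$, no sum $\beta_i+\beta_j$ is a root. Thus the vectors $x_{\beta_j}$ commute.

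The operator $\ad x_{\beta_i}\ad x_{\beta_j}\ad x_{\beta_k}$ therefore annihilates $\h\otimes\h$, while on $\Sym(\h)$ it acts as $-x_{\beta_i}x_{\beta_j}x_{\beta_k}\nabla_{\beta_i}\nabla_{\beta_j}\nabla_{\beta_k}$. It follows that $\tau(\xi)$ has degree at most two for all $\xi\in N_0$.

Let $\tau_2$ be the quadratic component of $\tau$, and view $\tau_2(\xi)$ as a quadratic form on $\h^*$. Applying $(\ad x_\alpha)^2$ gives
\[
\tau_2(\xi)(\alpha)\,x_\alpha^2=\alpha^2(\xi)\,\tau_2(x_\alpha\otimes x_\alpha)\qquad\forall\;\xi\in N_0,\ \alpha\in R .
\]
Hence $\tau_2(\xi)(\alpha)=\mu_\alpha\,\alpha^2(\xi)$ for a scalar $\mu_\alpha$. By equivariance under the Weyl group, $\mu_\alpha$ depends only on the length of $\alpha$. If there are two root lengths, choose orthogonal short roots $\alpha,\beta$ for which $\alpha\pm\beta$ are long roots. The parallelogram law gives $(\mu_{\alpha+\beta}-\mu_\alpha)(\alpha^2+\beta^2)=0$ on $N_0$. So in all cases $\mu_\alpha$ is a constant $\mu$.

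A quadratic form vanishing on all roots is zero, as one sees by evaluating it on sums of simple roots along paths. Therefore $\sigma-\lambda S-\mu\,\circ$ maps $N_0$, and hence $N$, into $\C\oplus\g$. By \eqref{eq:HomN}, it is a multiple of $\diamond$. \qed

\subsection{Concluding remarks}\label{ssec:concluding}
We finish by indicating what was known before, and where the ingredients of our proofs come from.

\begin{enumerate}\setlength{\itemsep}{3pt}
\item In type $A$, flatness was proved in \cite{Gu} for $\Lsl_r$ with $r\geq4$, by means of Schur--Weyl duality with Cherednik algebras. Versions for $\mathfrak{gl}_r$ have been obtained from quantized instanton moduli spaces \cite{Co} and from Deligne categories \cite{EKR,Kal}. Costello also proved a uniqueness theorem in a stable setting for general linear Lie superalgebras \cite{Co}. These methods use the vector representation in an essential way. Theorems \ref{thm:main} and \ref{thm:class} apply to each $\g$ separately, including the exceptional ones.

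\item For $\mathfrak{gl}_r$, a meromorphic coproduct was constructed by Gaiotto, Rap\v{c}\'ak and Zhou \cite{GRZ}. Formula \eqref{eq:Delta} is its analogue with the permutation operator replaced by $\Omega$. The use of the term $z\,h\otimes1$ in Section \ref{ssec:Delta-2} is modelled on the rigidity arguments of \cite{GTLW}.

\item The strategy of deducing a Poincar\'e--Birkhoff--Witt theorem from a coproduct and one good representation was used for simply laced affine Yangians in \cite{GRW}. That argument requires a representation whose classical limit is faithful. Here primitivity and translation invariance reduce the requirement to $\zeta\neq0$.

\item In type $A$, the operators of Theorem \ref{thm:faithful} are the symmetries of spin Calogero systems; see \cite{BHW,GRZ}. Our choice of $\B$ was suggested by \cite{Co}, together with the fact that the moduli space of one instanton is the product of $\C^2$ and the minimal nilpotent orbit. We expect $\pi_n(D_c)$ to quantize the Uhlenbeck space of $n$ instantons on $\C^2$, but we have not proved this.
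\end{enumerate}

\begin{thebibliography}{GTLW}

\bibitem[BHW]{BHW} D. Bernard, K. Hikami and M. Wadati, \emph{The Yangian deformation of the W-algebras and the Calogero--Sutherland system}, arXiv:hep-th/9412194.

\bibitem[BJ]{BJ} A. Braverman and A. Joseph, \emph{The minimal realization from deformation theory}, J. Algebra \textbf{205} (1998), 13--36.

\bibitem[Co]{Co} K. Costello, \emph{Holography and Koszul duality: the example of the M2 brane}, arXiv:1705.02500.

\bibitem[EKR]{EKR} P. Etingof, D. Kalinov and E. Rains, \emph{New realizations of deformed double current algebras and Deligne categories}, Transform. Groups \textbf{28} (2023).

\bibitem[GRZ]{GRZ} D. Gaiotto, M. Rap\v{c}\'ak and Y. Zhou, \emph{Deformed double current algebras, matrix extended $\mathcal W_\infty$ algebras, coproducts, and intertwiners from the M2-M5 intersection}, arXiv:2309.16929.

\bibitem[Ga]{Ga} D. Garfinkle, \emph{A new construction of the Joseph ideal}, Ph.D. thesis, MIT, 1982.

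\bibitem[GTLW]{GTLW} S. Gautam, V. Toledano Laredo and C. Wendlandt, \emph{The meromorphic $R$-matrix of the Yangian}, Progr. Math. \textbf{340}, Birkh\"auser, 2021, 201--269.

\bibitem[GWX]{GWX} S. Gautam, C. Wendlandt and S. Xu, \emph{On the uniqueness of Yangians}, arXiv preprint, June 2025.

\bibitem[Gu]{Gu} N. Guay, \emph{Affine Yangians and deformed double current algebras in type A}, Adv. Math. \textbf{211} (2007), 436--484.

\bibitem[GNW]{GNW} N. Guay, H. Nakajima and C. Wendlandt, \emph{Coproduct for Yangians of affine Kac--Moody algebras}, Adv. Math. \textbf{338} (2018), 865--911.

\bibitem[GRW]{GRW} N. Guay, V. Regelskis and C. Wendlandt, \emph{Vertex representations for Yangians of Kac--Moody algebras}, J. \'Ec. polytech. Math. \textbf{6} (2019), 665--706.

\bibitem[GY]{GY} N. Guay and Y. Yang, \emph{On deformed double current algebras for simple Lie algebras}, Math. Res. Lett. \textbf{24} (2017), 1307--1384.

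\bibitem[Jo]{Jo} A. Joseph, \emph{The minimal orbit in a simple Lie algebra and its associated maximal ideal}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{9} (1976), 1--29.

\bibitem[Kal]{Kal} D. Kalinov, \emph{Deformed double current algebras via Deligne categories}, arXiv preprint, 2021.

\bibitem[Kas]{Kas} C. Kassel, \emph{K\"ahler differentials and coverings of complex simple Lie algebras extended over a commutative algebra}, J. Pure Appl. Algebra \textbf{34} (1984), 265--275.

\bibitem[LL]{LL} G. F. Leger and E. M. Luks, \emph{Generalized derivations of Lie algebras}, J. Algebra \textbf{228} (2000), 165--203.

\bibitem[TLY]{TLY} V. Toledano Laredo and Y. Yang, \emph{The elliptic Casimir connection of a simple Lie algebra}, arXiv preprint, 2018.

\end{thebibliography}

\end{document}
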